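\documentclass[a4paper,11pt]{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\def\bR{\mathbb{R}}\def\bC{\mathbb{C}}\def\bH{\mathbb{H}}\def\bK{\mathbb{K}}
\def\bX{\mathbb{X}}\def\bB{\mathbb{B}}
\def\cN{\mathcal{N}}\def\cK{\mathcal{K}}\def\cV{\mathcal{V}}\def\cW{\mathcal{W}}
\def\cC{\mathcal{C}}\def\cT{\mathcal{T}}\def\cM{\mathcal{M}}\def\cZ{\mathcal{Z}}
\def\fh{\mathfrak{h}}\def\fa{\mathfrak{a}}\def\fn{\mathfrak{n}}\def\fq{\mathfrak{q}}
\def\fc{\mathfrak{c}}\def\fM{\mathfrak{M}}\def\sH{\mathsf{H}}\def\sL{\mathsf{L}}
\def\eps{\varepsilon}\def\ph{\varphi}\def\g{\gamma}\def\dG{d\Gamma}
\def\he{\hat\eta}\def\la{\langle}\def\ra{\rangle}\def\one{\mathbf{1}}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\ran}{ran}\DeclareMathOperator{\re}{Re}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
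\numberwithin{equation}{section}

\begin{document}

\title{Second Order Energy of Distinguishable Particles\\ and of Many-Flavour Fermions\\ in the Gross-Pitaevskii Regime}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study $N$ trapped, possibly rotating particles with a repulsive interaction of scattering length $\fa/N$. They are either distinguishable, or fermions with a number of flavours proportional to $N$. We prove that low-energy states have a bounded number of excitations over a mixed condensate, and we determine the ground state energy up to $o(1)$. For the absolute ground state of a rotating gas, this gives the term that follows the leading order found in \cite{S03}.
\end{abstract}

\section{Introduction}

Let $N$ particles move in $\bR^3$, with the Hamilton operator
\begin{equation}\label{eq:HN}
H_N=\sum_{i=1}^N h_i+\sum_{i<j}N^2V(N(x_i-x_j)),\qquad h=(-i\nabla+A)^2+V_{\rm ext}.
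\end{equation}
The interaction $V\geq0$ is bounded, radial and compactly supported, with scattering length $\fa>0$. We put $g=8\pi\fa$. We assume that $A$ is $C^1$, that $V_{\rm ext}\geq0$ is continuous and tends to infinity at infinity, and that $A,\nabla A,V_{\rm ext}$ are polynomially bounded. Rotating traps correspond to a linear $A$.

We fix an integer $k\geq1$ and let $H_N$ act on
\begin{equation}\label{eq:space}
{\textstyle\bigwedge^N}\big(L^2(\bR^3)\otimes\bC^q\big),\qquad N=kq,\quad q\to\infty .
\end{equation}
This describes fermions with $q$ flavours, on which $H_N$ does not act. We write $E_N$ for the ground state energy. For $k=1$ the Pauli principle is no restriction. Giving each particle its own flavour and antisymmetrizing embeds $L^2(\bR^{3N})$ isometrically into (\ref{eq:space}), and intertwines all permutation invariant operators. So for $k=1$, $E_N$ is the \emph{absolute} ground state energy, with no symmetry imposed.

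For bosons, (\ref{eq:HN}) is well understood. Lieb-Seiringer-Yngvason \cite{LSY} found the leading order of the energy, and Lieb-Seiringer proved condensation, first without and then with rotation \cite{LS,LS2}. On the torus, Boccato-Brennecke-Cenatiempo-Schlein showed that the number of excitations is bounded \cite{BBCS} and computed the energy up to $o(1)$ \cite{BBCS2}. For non-rotating traps, the same was done in \cite{NNRT,BSS1,NT,BSS2}. In all these second order results, almost all particles occupy one orbital.

Without rotation the absolute ground state is bosonic. Seiringer \cite{S02,S03} discovered that this fails in axially symmetric rotating traps at large coupling. He proved that $E_N/N$ converges to the minimum of a functional of density matrices, and that the reduced densities converge to tensor powers of its minimizer. At large coupling this minimizer has rank at least two, and the ground state degeneracy is exponentially large. To our knowledge, neither a bounded error nor the next term of the energy has been obtained in this situation.

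Fermions with many flavours are expected to behave partly like bosons \cite{YY}, as has been observed with ytterbium atoms \cite{Song}. The rigorous second order results for fermions that we know of keep the number of flavours fixed; see \cite{BNPSS,CHN} for the random phase approximation at high density and \cite{GHNS} for the dilute gas.

\medskip

To state our results, let $\nu=1/k$ and
\begin{equation}\label{eq:DM}
e=\min\Big\{\tr h\g+\frac g2\int\rho_\g^2\;:\;0\leq\g\leq\nu,\ \tr\g=1\Big\},
\end{equation}
where $\g$ acts on $L^2(\bR^3)$ and $\rho_\g$ is its density. For $k=1$ this is Seiringer's functional. Minimizers exist because $h$ has compact resolvent, and we denote their set by $\fM$. By strict convexity they all have the same density $\rho$, and they minimize $\tr(h+g\rho)\g$. Let $\mu$ be the mean of the $k$-th and $(k+1)$-th eigenvalues of $h+g\rho$, and put
\[
\fh=h+g\rho-\mu,\qquad P_-=\one(\fh<0),\qquad P_0=\one(\fh\leq0).
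\]
Then $\fM=\{\g:\nu P_-\leq\g\leq\nu P_0,\ \rho_\g=\rho\}$. We call $\ker\fh$ the \emph{shell}; it may be trivial. By the diamagnetic inequality, Agmon's estimate and elliptic regularity, the eigenfunctions of $\fh$ are $C^1$ and decay exponentially together with their gradients.

With $\dG(O)=\sum_iO_i$, the operator
\[
\cN=\dG(1-P_0)+\big[q\tr P_--\dG(P_-)\big]\geq0
\]
counts particles above the shell and holes below it.

\begin{theorem}\label{thm:1}
There are $c,C>0$ such that, for all sufficiently large $N=kq$,
\begin{equation}\label{eq:thm1}
|E_N-Ne|\leq C\qquad\text{and}\qquad H_N\geq Ne+c\,\cN-C .
\end{equation}
\end{theorem}

{\it Remark:} A state with energy at most $Ne+Z$ thus has $\la\cN\ra\leq C(Z+1)$. For $k=1$, (\ref{eq:thm1}) holds on all of $L^2(\bR^{3N})$. On the symmetry type with Young diagram $\lambda$ we have $\dG(P_0)\leq\lambda_1+\dots+\lambda_r$, where $r=\tr P_0$. Hence the diagram of any absolute ground state has a bounded number of boxes outside its first $r$ rows.

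\medskip

Next we identify the bounded term. Given $\g\in\fM$, choose an orthonormal basis with $\fh\ph_n=\eps_n\ph_n$ and $\g\ph_n=\g_n\ph_n$. Let $I=\{(m,n):\g_m>\g_n\}$, so that $\eps_m\leq0\leq\eps_n$ on $I$. Let $b_{mn}$ be the annihilation operators on the bosonic Fock space over $\ell^2(I)$. For real $w$, put
\[
F(w)=\int w(x)F(x)\,dx=\sum_{(m,n)\in I}(\g_m-\g_n)^{1/2}\big(\la\ph_m,w\ph_n\ra\,b_{mn}+\text{h.c.}\big).
\]
With the Gaussian $J_\ell(x)=(4\pi\ell^2)^{-3/2}e^{-x^2/4\ell^2}$, we define
\begin{equation}\label{eq:Hell}
\begin{split}
\bH_\ell={}&\sum_{(m,n)\in I}(\eps_n-\eps_m)\,b_{mn}^*b_{mn}+\frac g2\iint J_\ell(x-y)F(x)F(y)\,dxdy\\
&-\frac g2J_\ell(0)+\frac{2\sqrt{2\pi}\,\fa^2}{\ell}\int\rho^2 .
\end{split}
\end{equation}
The first line is the Hamiltonian of the random phase approximation for a smeared contact interaction. The second line removes the divergences of its first two Born terms. Let $E^{(\ell)}(\g)$ be the infimum of $\bH_\ell$ over unit vectors in the form domain of $\sum(1+\eps_n-\eps_m)b_{mn}^*b_{mn}$.

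\begin{theorem}\label{thm:2}
The limit $E_{\rm Bog}(\g)=\lim_{\ell\to0}E^{(\ell)}(\g)$ exists, uniformly in $\g\in\fM$, and
\begin{equation}\label{eq:thm2}
E_N=Ne+\inf_{\g\in\fM}E_{\rm Bog}(\g)+o(1)\qquad\text{as }N=kq\to\infty .
\end{equation}
\end{theorem}

{\it Remark:} The second term depends on $V$ only through $\fa$. We assume neither smallness of $V$ nor uniqueness or non-degeneracy of the minimizer. In the axially symmetric setting of \cite{S03}, $\fM$ is a single point. Unlike \cite{S03}, we do not allow hard cores, and we obtain no rate for the error in (\ref{eq:thm2}).

\medskip

Section \ref{sec:ph} contains a localization formula and a lower bound with error $o(N)$. In Section \ref{sec:ren} we renormalize the interaction. Section \ref{sec:form} introduces a quadratic form on Fock space and states three propositions about it. We prove the theorems in Section \ref{sec:main}, and the three propositions in Sections \ref{sec:q}--\ref{sec:low}.

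We use two ideas from the bosonic literature. The first is to complete squares with the help of the two-body problem, as in Brooks \cite{Br} and Brennecke-Brooks-Caraci-Oldenburg \cite{BBCO}; see also \cite{NNRT}. The second is to localize the number of excitations \cite{LSo,LNSS} and to dispose of sectors with many excitations by a leading order bound, as in \cite{BBCS}. The new difficulty is that the condensate is not a vector that could be factored out. For $k=1$ it is the space $(\ran P_0)^{\otimes N}$, and it carries non-commuting density fluctuations of zero frequency. We therefore work only with permutation invariant operators on the original space. We localize the occupation matrix of the shell, and we obtain the second order lower bound from the second moments of the fluctuations.

\section{Particle-Hole Excitations}\label{sec:ph}

For a cutoff $K\geq1$, let $P=\one(\fh\leq K)$ and $Q=1-P$. We write
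\[
\cN_Q=\dG(Q),\qquad\cN_1=\dG(P-P_0),\qquad H_P=\dG(\fh P)-q\tr\fh P_- .
\]
Constants $c,C$ do not depend on $N$, $K$, $\ell$ or $\g$, whereas $C_K$ may depend on $K$. By $\tau_K$ we denote quantities that tend to zero as $K\to\infty$, uniformly in the other parameters. Terms $o(1)$ refer to $N\to\infty$ at fixed $K$. The indices $a,a'$ always run over the eigenfunctions in $\ran P$.

Since $e=\nu\tr\fh P_-+\mu-\frac g2\int\rho^2$, we have, with $V_N=N^2V(N\cdot)$,
\begin{equation}\label{eq:dec}
H_N-Ne=H_P+\dG(\fh Q)+\sum_{i<j}V_N(x_i-x_j)-g\,\dG(\rho)+\frac g2N\int\rho^2 .
\end{equation}
Each orbital holds at most $q$ particles, so $H_P\geq c(\cN-\cN_Q)$.

Let $c_{n\sigma}$ annihilate a fermion of flavour $\sigma$ in $\ph_n$, and put
\[
T_{mn}=\dG(|\ph_m\ra\la\ph_n|)=\sum_\sigma c_{m\sigma}^*c_{n\sigma},\qquad G_{mn}=N^{-1/2}(T_{mn}-N\g_m\delta_{mn}).
\]
For $m\neq n$,
\begin{equation}\label{eq:su2}
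T_{mn}^*T_{mn}\leq T_{nn}(T_{mm}+1),\qquad T_{mn}^*T_{mn}\leq(q-T_{mm})(q-T_{nn}+1).
\end{equation}
Indeed, $T_{mn}$ is the lowering operator of a spin with third component $s_3=(T_{nn}-T_{mm})/2$. The total spin satisfies $2s\leq T_{mm}+T_{nn}$ and $2s\leq2q-T_{mm}-T_{nn}$, and $T_{mn}^*T_{mn}=(s+s_3)(s-s_3+1)$. The same bounds hold for any two orthonormal orbitals. In particular $G_{mn}^*G_{mn}\leq C(\cN+1)$ if $m\neq n$ are not both in the shell.

\begin{lemma}\label{lm:IMS}
Let $O=P_0OP_0$ be self-adjoint and $\hat O=\dG(O)/N$. Let $\chi_t$ be finitely many smooth real functions with bounded derivatives and $\sum_t\chi_t^2=1$. Then, with a constant depending on $O$ and on the $\chi_t$,
\[
\pm\Big(H_N-\sum_t\chi_t(\hat O)H_N\chi_t(\hat O)\Big)\leq CN^{-2}(H_N+N).
\]
\end{lemma}
\begin{proof}
Let $W\geq0$ be one of the terms of (\ref{eq:HN}). Let $\pi_\alpha$ be the spectral projections of the sum of the $O_i$ over the one or two particles in $W$, and let $\hat O'$ be the contribution of the other particles to $\hat O$. Then
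\[
W-\sum_t\chi_tW\chi_t=\frac12\sum_{\alpha,\beta,t}\Big[\chi_t\Big(\hat O'+\frac\alpha N\Big)-\chi_t\Big(\hat O'+\frac\beta N\Big)\Big]^2\pi_\alpha W\pi_\beta .
\]
The sum is finite, and the squares are $O(N^{-2})$ and commute with $W$. Each $\pi_\alpha$ is a combination of the identity and of products that project at least one particle into $\ran P_0$. Hence $\pi_\alpha h_i\pi_\alpha\leq C(h_i+1)$. Since $\|V_N\|_1=C/N$ and the eigenfunctions are bounded, also $\pi_\alpha V_N\pi_\alpha\leq C(V_N+N^{-1})$. Now sum over $W$.
\end{proof}

The lemma applies to $\cN/N$, which equals $\hat O$ plus a constant for $O=-P_0-P_-$. The following bound is proved in Appendix \ref{app:lead}.

\begin{prop}\label{prop:lead}
There is $c>0$ such that, for every $\theta>0$ and all large $N$,
\[
H_N\geq Ne+c\,\cN-\theta N .
\]
\end{prop}

\section{Renormalization of the Interaction}\label{sec:ren}

Let $f$ solve $-2\Delta f+Vf=0$ with $f\to1$ at infinity, so that $\int Vf=g$. On $L^2(\bR^6)$, let
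\[
\sH=\fh_1+\fh_2,\qquad\Pi=P\otimes P,\qquad R=(Q\otimes Q)\,\sH^{-1},
\]
with the inverse taken on $\ran(Q\otimes Q)$. Functions on $\bR^3$ act there as functions of $x-y$.

Let $J$ be either $Vf/g$ or the Gaussian $J_1$. For $0<\lambda\leq1$, put $J_\lambda=\lambda^{-3}J(\cdot/\lambda)$, $\omega_\lambda=(-2\Delta)^{-1}J_\lambda$ and
\[
\kappa_\lambda=RJ_\lambda\Pi,\qquad\zeta_\lambda=\omega_\lambda\Pi-\kappa_\lambda,\qquad S_\lambda=\Pi(J_\lambda\omega_\lambda-J_\lambda RJ_\lambda)\Pi .
\]
We also view elements of $L^2(\bR^6)$ as integral operators on $L^2(\bR^3)$, with operator norm $\|\cdot\|_{\rm op}$. The next lemma is proved in Appendix \ref{app:two}.

\begin{lemma}\label{lm:two}
Let $u=\ph_a\otimes\ph_{a'}$. The limits below, for $\lambda\to0$, are the same for both choices of $J$.
\begin{itemize}
\item[i)] $\zeta_\lambda u$ converges in the form domain of $\sH$. The function $\kappa_\lambda u$ extends to an $L^2(\bR^6)$-continuous function of $\lambda\in[0,1]$, and it is bounded in $L^4_xL^2_y$.
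\item[ii)] If $\ph_a,\ph_{a'}\in\ran P_0$, then $\|\kappa_\lambda u\|\leq\tau_K$.
\item[iii)] $\fh_1^{1/2}\kappa_\lambda u$ converges in $\|\cdot\|_{\rm op}$, and $\|\fh_1^{1/2}\kappa_\lambda u\|_{\rm op}\leq CK^{-1/2}\|\ph_a\|_\infty\|\ph_{a'}\|_\infty$.
\item[iv)] $S_\lambda$ converges to a matrix $S$.
\end{itemize}
\end{lemma}

In the $N$-particle problem we take $J=Vf/g$ and $\lambda=1/N$. With $f_N=f(N\cdot)$, this gives $U:=V_Nf_N=(g/N)J_\lambda$ and $1-f_N=(g/N)\omega_\lambda$. We define
\[
\eta=RU\Pi=\frac gN\kappa_\lambda,\qquad Y_i=\sum_{j\neq i}\eta_{ij},\qquad X=\sum_{i<j}\eta_{ij},
\]
and the two non-negative operators
\[
\cK=\sum_i(Q_i+Y_i)^*\fh_i(Q_i+Y_i),\qquad\cV=\sum_{i<j}\big[(1-f_N\Pi)^*V_N(1-f_N\Pi)\big]_{ij}.
\]
The $\eta_{ij}$ commute, since the product of two of them vanishes if they share an index. In second quantized form, with $n,n'$ running over $\ran Q$,
\begin{equation}\label{eq:X}
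X=\frac12\sum\la\ph_n\otimes\ph_{n'},N\eta\,\ph_a\otimes\ph_{a'}\ra\,G_{na}G_{n'a'},\qquad\cK=\sum_{n,\sigma}\eps_n\,\xi_{n\sigma}^*\xi_{n\sigma},
\end{equation}
where $\xi_{n\sigma}=c_{n\sigma}+[c_{n\sigma},X]$.

Let $(w_\alpha)$ be a real orthonormal basis of the span of the products $\bar\ph_a\ph_{a'}$. This span contains $\rho$. With $p(x)=P(x,x)$, we put
\begin{gather*}
D_\alpha=N^{-1/2}\Big(\dG(Pw_\alpha P)-N\!\int\! w_\alpha\rho\Big),\qquad B_\alpha=N^{-1/2}\dG(Pw_\alpha Q),\\
\cW=\frac g2\sum_\alpha D_\alpha^2+g\sum_\alpha(B_\alpha^*D_\alpha+D_\alpha B_\alpha),\qquad\cC=-\frac g{2N}\dG(PpP)+\frac{g^2}{N^2}\sum_{i<j}S_{ij}.
\end{gather*}
Note that $\|\cC\|\leq C_K$.

\begin{prop}\label{prop:ren}
There is $K_0$, and for each $K\geq K_0$ there is $\delta_K>0$, such that the following holds for large $N$. If $\Psi$ is a unit vector in the form domain of $H_N$ with $\Psi=\one(\cN_1\leq\delta_KN)\Psi$, then
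\begin{gather}
\big|\la H_N-Ne\ra-\la H_P+\cK+\cV+\cW+\cC\ra\big|\leq C\la\cN_Q\ra+o(1),\label{eq:ren}\\
\la H_N-Ne\ra\geq c\,\Big\la\cN+\cK+\sum_\alpha D_\alpha^2\Big\ra-C_K .\label{eq:coer}
\end{gather}
Moreover, taking $K=K_0$, we have for all $K'\geq K_0$
\begin{equation}\label{eq:tight}
\la\dG(\one(\fh>K'))\ra\leq\tau_{K'}\la\cK+\cN+1\ra .
\end{equation}
\end{prop}

\begin{proof}
We expand $\cK$ and $\cV$, and use $\sH\eta=(Q\otimes Q)U\Pi$ and $\eta^*\sH\eta=\Pi URU\Pi$. This gives the identity
\begin{equation}\label{eq:id}
\dG(\fh Q)+\sum_{i<j}V_N(x_i-x_j)=\cK+\cV-\cT+\sum_{i<j}\Big[\Pi U\Pi+\frac{g^2}{N^2}S_\lambda\Big]_{ij}+\cM+\cM^*,
\end{equation}
where $\cT=\sum\eta_{ij}^*\fh_i\eta_{il}$, summed over distinct $i,j,l$, and $\cM=\sum_{i\neq j}Q_iP_jU_{ij}P_iP_j$.

{\it The terms with $U$.} The density $J$ is even and $\bar\ph_a\ph_{a'}\in H^1$. Hence $\Pi U\Pi=\frac gN\sum_\alpha Pw_\alpha P\otimes Pw_\alpha P+O(N^{-3})$. Since $\sum_\alpha(Pw_\alpha P)^2=PpP$, we find
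\[
\sum_{i<j}\Big[\Pi U\Pi+\frac{g^2}{N^2}S_\lambda\Big]_{ij}-g\,\dG(P\rho P)+\frac g2N\int\rho^2=\frac g2\sum_\alpha D_\alpha^2+\cC+o(1).
\]
Next, with $v_{aa'}=J_\lambda*(\bar\ph_a\ph_{a'})$,
\[
\cM=\frac gN\sum_{a,a'}\Big[\dG(Qv_{aa'}P)\,T_{aa'}-\dG\big(Qv_{aa'}|\ph_a\ra\la\ph_{a'}|\big)\Big].
\]
We have $\|v_{aa'}-\bar\ph_a\ph_{a'}\|_2\leq C_K/N$. By (\ref{eq:su2}), dropping the second term and replacing $v_{aa'}$ by $\bar\ph_a\ph_{a'}$ changes $\la\cM\ra$ by at most $C_KN^{-1/2}\la\cN_Q\ra^{1/2}$. Up to this error, $\cM-g\,\dG(Q\rho P)=g\sum_\alpha B_\alpha^*D_\alpha$. The last piece of $\dG(\rho)$ satisfies $0\leq\dG(Q\rho Q)\leq C\cN_Q$.

{\it The three-body term.} Let $\Psi_{aa'}$ be the contraction of $\Psi$ with $\ph_a\otimes\ph_{a'}$ in the first two variables. Consider $\Theta=\sum|\theta^{aa'}\ra\la\ph_a\otimes\ph_{a'}|$, with kernels $\theta^{aa'}(x,\cdot)\in\ran Q$. In $\la\Theta_{12}\Psi,\Theta_{13}\Psi\ra$ we integrate over $x_2$ and $x_3$ first, and then apply Cauchy-Schwarz in the other variables. This gives
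\begin{equation}\label{eq:three}
|\la\Theta_{12}\Psi,\Theta_{13}\Psi\ra|\leq\Big(\sum_{a,a'}\|\theta^{aa'}\|_{\rm op}\|Q_3\Psi_{aa'}\|\Big)^2 .
\end{equation}
We always have $\|\Psi_{aa'}\|^2\leq1$ and $N\|Q_3\Psi_{aa'}\|^2\leq\la\cN_Q\ra$. If $\ph_a$ or $\ph_{a'}$ lies outside $\ran P_0$, both bounds improve by a factor $2\delta_K$. With $\Theta=\fh_1^{1/2}\eta$, Lemma \ref{lm:two} iii) yields
\[
|\la\cT\ra|\leq(CK^{-1}+C_K\delta_K)\la\cN_Q\ra .
\]
Together with (\ref{eq:dec}), this proves (\ref{eq:ren}) for small $\delta_K$.

{\it Coercivity.} We apply (\ref{eq:three}) with $\Theta=\eta$, and add the diagonal terms. By Lemma \ref{lm:two} i) and ii),
\[
\sum_i\|Y_i\Psi\|^2\leq(\tau_K+C_K\delta_K)\la\cN_Q+1\ra .
\]
We choose $K_0$ and $\delta_K$ so that the prefactor is at most $1/4$. Writing $Q_i=(Q_i+Y_i)-Y_i$, we obtain
\begin{equation}\label{eq:NQ}
\la\cN_Q\ra\leq4K^{-1}\la\cK\ra+1 .
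\end{equation}
Inserting $\one(\fh_i>K')$ in this argument gives (\ref{eq:tight}), because the kernels of $N\eta$ stay in a compact subset of $L^2(\bR^6)$.

By Bessel's inequality, $\sum_\alpha|Qw_\alpha\ph_a\ra\la Qw_\alpha\ph_a|\leq\|\ph_a\|_\infty^2Q$. Hence (\ref{eq:su2}) gives
\[
\sum_\alpha\|B_\alpha\Psi\|^2\leq\Big(\sum_a\|\ph_a\|_\infty N^{-1/2}\la(T_{aa}+1)\cN_Q\ra^{1/2}\Big)^2\leq C\la\cN_Q\ra
\]
for small $\delta_K$ and large $N$. Therefore $\la\cW\ra\geq\frac g4\sum_\alpha\la D_\alpha^2\ra-C\la\cN_Q\ra$. Now (\ref{eq:coer}) follows from (\ref{eq:ren}) and (\ref{eq:NQ}), after enlarging $K_0$.
\end{proof}

\section{The Bogoliubov Form}\label{sec:form}

Fix $\g\in\fM$ and $K\geq K_0$. We abbreviate $s=(m,n)\in I$, and let $I_>$ be the set of modes with $\eps_n>K$. We put
\[
\fn=\sum_{s\in I:\,\eps_n>\eps_m}b_s^*b_s,\qquad\fn_>=\sum_{s\in I_>}b_s^*b_s .
\]
We split $F=F^\leq+F^>$, where $F^>(w)=\bB(w)+\bB(w)^*$ contains the modes in $I_>$ and $\bB(w)$ is its annihilation part.

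For $\ell\in[0,1]$, using the Gaussian in Lemma \ref{lm:two}, we define a symmetric matrix on $I_>$ by
\[
\he^\ell_{ss'}=g\,(\g_m\g_{m'})^{1/2}\la\ph_n\otimes\ph_{n'},\kappa_\ell\,\ph_m\otimes\ph_{m'}\ra .
\]
Enlarging $K_0$, we may assume that $\|\he^\ell\|_{\rm HS}\leq1/8$. With $|Z|^2=Z^*Z$, let
\[
\bK^\ell=\sum_{s\in I_>}\eps_n\Big|b_s+\sum_{s'}\he^\ell_{ss'}b_{s'}^*\Big|^2 .
\]
The limit of the operators in (\ref{eq:ren}) will be the quadratic form
\begin{equation}\label{eq:q}
\begin{split}
\fq_K={}&\sum_{s\in I}\big(\eps_n\one(\eps_n\leq K)-\eps_m\big)b_s^*b_s+\bK^0\\
&+\frac g2\sum_\alpha F^\leq(w_\alpha)^2+g\sum_\alpha F^\leq(w_\alpha)F^>(w_\alpha)+\fc_K,
\end{split}
\end{equation}
with $\fc_K=-\frac g2\int p\rho+\frac{g^2}2\tr S(\g\otimes\g)$. Its domain consists of the vectors on which $\bK^0$ and the total number of bosons have finite expectation. For $t\geq0$, let $e_K^t(\g)$ be the infimum of $\fq_K+t\fn_>$ over unit vectors. The following propositions hold for $K\geq K_0$, with $K_0$ large enough.

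\begin{prop}\label{prop:q}
For every fixed $t\geq0$,
\[
\limsup_{\ell\to0}\ \sup_{\g\in\fM}\big|E^{(\ell)}(\g)-e^t_K(\g)\big|\leq\tau_K .
\]
\end{prop}

\begin{prop}\label{prop:up}
There is $t_0\geq0$, independent of $K$, such that for every $\g\in\fM$
\[
\limsup_{N\to\infty}\,(E_N-Ne)\leq e_K^{t_0}(\g).
\]
\end{prop}

\begin{prop}\label{prop:low}
We have
\[
\liminf_{N\to\infty}\,(E_N-Ne)\geq\inf_{\g\in\fM}e^0_K(\g)-\tau_K .
\]
\end{prop}

The proof of Prop. \ref{prop:low} uses Theorem \ref{thm:1}. The proofs of the other two do not.

\section{Proof of Theorems \ref{thm:1} and \ref{thm:2}}\label{sec:main}

\begin{proof}[Proof of Theorem \ref{thm:1}]
Prop. \ref{prop:up} gives $E_N\leq Ne+C$. For the operator bound, take $K=K_0$ and $\delta=\delta_{K_0}$. Choose smooth functions of $\cN/N$ with $\chi_1^2+\chi_2^2=1$, such that $\cN\leq\delta N$ on the support of $\chi_1$ and $\cN\geq\delta N/2$ on the support of $\chi_2$. Since $\cN_1\leq\cN$, (\ref{eq:coer}) gives
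\[
\chi_1(H_N-Ne)\chi_1\geq(c\cN-C)\chi_1^2 .
\]
Prop. \ref{prop:lead} with $\theta=c\delta/4$ gives $\chi_2(H_N-Ne)\chi_2\geq\frac c2\cN\chi_2^2$. By Lemma \ref{lm:IMS},
\[
(1+CN^{-2})(H_N-Ne)\geq\frac c2\,\cN-C .
\]
This implies (\ref{eq:thm1}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:2}]
Since $K$ is arbitrary, Prop. \ref{prop:q} shows that $E^{(\ell)}(\g)$ is uniformly Cauchy as $\ell\to0$. Its limit satisfies $|E_{\rm Bog}(\g)-e_K^t(\g)|\leq\tau_K$ for $t=0$ and $t=t_0$. We insert this in Prop. \ref{prop:up} and Prop. \ref{prop:low}, and let $K\to\infty$.
\end{proof}

\section{Analysis of $\fq_K$}\label{sec:q}

In this section we prove Prop. \ref{prop:q}. All estimates are uniform in $\g$.

\medskip

{\it Step 1. (Completing the square.)} A Gaussian integral gives $\int J_\ell\omega_\ell=(8\sqrt2\,\pi^{3/2}\ell)^{-1}$. So the last term in (\ref{eq:Hell}) is $\frac{g^2}2\int J_\ell\omega_\ell\int\rho^2$.

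In $\bH_\ell$, consider the interaction term with two factors $F^>$, and put it in normal order. Its pair creation part is $\frac12\sum(\eps_n+\eps_{n'})\he^\ell_{ss'}b_s^*b_{s'}^*$. Its number conserving part is bounded by $C\fn_>$, since $\|J_\ell\|_1=1$. Its constant is
\[
\frac g2J_\ell(0)-\frac g2\iint J_\ell(x-y)\g(y,x)P(x,y)\,dxdy .
\]
Normal ordering $\bK^\ell$ produces $\sum_{I_>}\eps_nb_s^*b_s$ and the same pair terms. It also produces the constant $\frac{g^2}2\tr(\g\otimes\g)J_\ell RJ_\ell$, and a term bounded by $C\fn_>$, by Lemma \ref{lm:two} iii). Therefore
\begin{equation}\label{eq:Hq}
\pm(\bH_\ell-\fq_K^\ell)\leq C_1\fn_> ,
\end{equation}
with $C_1$ independent of $K$ and $\ell$. Here $\fq_K^\ell$ is (\ref{eq:q}) with $\bK^\ell$ in place of $\bK^0$, and with second line
\[
\frac g2\sum_{\alpha,\beta}\la w_\alpha,J_\ell*w_\beta\ra F^\leq(w_\alpha)F^\leq(w_\beta)+g\sum_\alpha F^\leq(w_\alpha)F^>(J_\ell*w_\alpha)+\fc_K^\ell ,
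\]
where
\[
\fc_K^\ell=-\frac g2\iint J_\ell(x-y)\g(y,x)P(x,y)+\frac{g^2}2\Big[\int J_\ell\omega_\ell\int\rho^2-\tr(\g\otimes\g)J_\ell RJ_\ell\Big].
\]
The function $J_\ell\omega_\ell$ is even, with second moment $O(\ell)$, and $\rho\in H^1$. Hence
\[
\tr(\g\otimes\g)J_\ell\omega_\ell=\int J_\ell\omega_\ell\int\rho^2+O(\ell),
\]
and Lemma \ref{lm:two} iv) gives $\fc_K^\ell\to\fc_K$. We set $\fq_K^0=\fq_K$.

\medskip

{\it Step 2. (Coercivity.)} Bessel's inequality gives
\begin{equation}\label{eq:Bb}
\sum_\alpha|\bB(J_\ell*w_\alpha)|^2\leq C\fn_> ,
\end{equation}
also for $\ell=0$. Writing $b=(b+\he b^*)-\he b^*$, we find $\fn_>\leq4K^{-1}\bK^\ell+1$. Since $F^\leq$ commutes with $\bB$, Cauchy-Schwarz yields, for $0\leq\ell\leq\ell_0(K)$,
\begin{equation}\label{eq:qcoer}
\fq_K^\ell-C_1\fn_>\geq c\,\Big(\fn+\bK^\ell+\sum_\alpha F^\leq(w_\alpha)^2\Big)-C_K .
\end{equation}

We first use this with the cutoff $K_0$. It bounds $E^{(\ell)}(\g)$ from below, uniformly for small $\ell$. Testing with the vector that is annihilated by $b+\he^\ell b^*$ on $I_>$, and by $b_s$ for the other modes, bounds it from above. The matrices $\he^\ell$ with cutoff $K_0$ have uniformly small Hilbert-Schmidt tails. So the argument for (\ref{eq:tight}) shows that, for every larger cutoff $K$,
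\[
\fn_>\leq\tau_K(\bH_\ell+C).
\]
With (\ref{eq:Hq}), we conclude that for small $\ell>0$
\begin{equation}\label{eq:Eq}
\big|E^{(\ell)}(\g)-\inf(\fq_K^\ell+t\fn_>)\big|\leq\tau_K .
\end{equation}

{\it Step 3. (The limit $\ell\to0$.)} Write $\he=\he^\ell$. The operators $(1-\he\he^*)^{-1/2}(b+\he b^*)$ satisfy the canonical commutation relations. Since $\he$ is Hilbert-Schmidt, Shale's theorem \cite{DG} provides a unitary $\mathbb U_\ell$, acting on the modes in $I_>$, with
\[
\mathbb U_\ell^*(b+\he b^*)\mathbb U_\ell=(1-\he\he^*)^{1/2}b,\qquad\mathbb U_\ell^*\,b\,\mathbb U_\ell=(1-\he\he^*)^{-1/2}(b-\he b^*).
\]
Let $\eps$ denote multiplication by $\eps_n$. By Lemma \ref{lm:two}, $\he^\ell\to\he^0$ in Hilbert-Schmidt norm and $\eps^{1/2}\he^\ell\to\eps^{1/2}\he^0$ in operator norm. Expanding the square root, we see that $\eps^{1/2}(1-\he\he^*)^{1/2}-\eps^{1/2}$ is bounded and converges in norm.

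The forms $\mathbb U_\ell^*(\fq_K^\ell+t\fn_>)\mathbb U_\ell$ therefore have a common domain. They differ from the form at $\ell=0$ by at most a vanishing multiple of
\[
\mathbb U_0^*\Big(\fn+\bK^0+\sum_\alpha F^\leq(w_\alpha)^2+1\Big)\mathbb U_0 .
\]
By (\ref{eq:qcoer}), their infima converge to $e_K^t(\g)$. Together with (\ref{eq:Eq}), this proves Prop. \ref{prop:q}.\qed

\section{Analysis of Trial States}\label{sec:up}

In this section we prove Prop. \ref{prop:up}. We write $\he=\he^0$ and $\bX=\frac12\sum\he_{ss'}b_s^*b_{s'}^*$.

\medskip

{\it Step 1. (A form core.)} It suffices to test $\fq_K+t_0\fn_>$ on vectors $e^{-\bX}\Phi$, where $\Phi$ is a polynomial in finitely many $b_s^*$ applied to the vacuum. To see this, note that
\begin{equation}\label{eq:inter}
(b+\he b^*)\,e^{-\bX}=e^{-\bX}\,b .
\end{equation}
Hence $\mathbb U_0$ maps the vacuum to a multiple of its image under $e^{-\bX}$, and it maps each vector with finitely many bosons to some $e^{-\bX}\Phi$, where $\Phi$ has finitely many bosons. The conjugated form $\mathbb U_0^*\bK^0\mathbb U_0$ conserves the number of bosons, so such vectors form a core.

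On vectors with a bounded number of bosons, $e^{-\bX}$ is bounded above, also with the number operator as a weight. It is bounded below because it is triangular. By (\ref{eq:inter}), the expectation of $\bK^0$ in $e^{-\bX}\Phi$ is then comparable to $\sum_{I_>}\eps_n\|b_s\Phi\|^2$. We can thus approximate $\Phi$ by polynomials. We fix one, of degree $d$.

\medskip

{\it Step 2. (The $N$-particle state.)} Choose integers $0\leq N_m\leq q$ with $\sum N_m=N$ and $|N_m-N\g_m|\leq1$, and with $N_m=N\g_m$ whenever $\g_m\in\{0,\nu\}$. Let $\Omega_N$ be the Slater determinant in which $\ph_m$ is occupied by the flavours $1,\dots,N_m$. Then $H_P\Omega_N=\cN\Omega_N=0$.

In $\Omega_N$ the flavours are independent. Each $G_{mn}$ is $N^{-1/2}$ times a sum of bounded contributions from the single flavours, and it has mean $O(N^{-1/2})$. So only pairings survive in the expectation of a product of such operators, as in the non-commutative central limit theorem \cite{GvW}. Up to $O(N^{-1})$, the only non-zero covariances are $\la G_{mn}G_{nm}\ra=(\g_m-\g_n)_+$. Hence all moments converge to vacuum moments on Fock space, under the rule
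\begin{equation}\label{eq:rule}
G_{mn}\to(\g_m-\g_n)^{1/2}b_{mn}\quad\text{if }\g_m>\g_n,\qquad G_{mn}\to0\quad\text{if }\g_m=\g_n ,
\end{equation}
and its adjoint.

In $\Phi$, replace $b_{mn}^*$ by $(\g_m-\g_n)^{-1/2}G_{nm}$, with the modes from $I_>$ to the left, and replace the vacuum by $\Omega_N$. Call the result $\Phi_N$, and put $\Psi_N=e^{-X}\Phi_N$. Since $X$ does not increase $\cN_1$, we have $\cN_1\leq d$ on $\Psi_N$, and Prop. \ref{prop:ren} applies.

Let $\Theta$ be a vector with $\cN_Q=r$ and $\cN_1\leq d+1$. We decompose $X\Theta$ according to the set of particles in $\ran Q$. Each such set has $r+2$ elements, so Cauchy-Schwarz gives
\begin{equation}\label{eq:Xbd}
\|X\Theta\|^2\leq\binom{r+2}2\binom N2\|\eta_{12}\Theta\|^2\leq(r+2)^2\big(\tau_K+o(1)\big)\|\Theta\|^2 .
\end{equation}
For large $K_0$ and $N$, it follows that $\|X^j\Theta\|/j!\leq C_r2^{-j}\|\Theta\|$. Thus the series for $\Psi_N$ converges geometrically, uniformly in $N$. The first inequality in (\ref{eq:Xbd}) also allows us to approximate the kernel in (\ref{eq:X}) by finite sums, uniformly in $N$.

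\medskip

{\it Step 3. (The main terms.)} Under (\ref{eq:rule}),
\[
X\to\bX,\qquad D_\alpha\to F^\leq(w_\alpha),\qquad B_\alpha\to\bB(w_\alpha),\qquad T_{mn}/N\to\g_m\delta_{mn},
\]
and hence $\cC\to\fc_K$. The operators $H_P$ and $\cN_Q$ annihilate $\Omega_N$, and their commutators with $G_{nm}$ are multiples of $G_{nm}$. They therefore converge to the first sum in (\ref{eq:q}) and to $\fn_>$.

These limits can be taken term by term in the series for $\Psi_N$. Indeed, $H_P$, $\cN_Q$ and $B_\alpha^*B_\alpha$ are bounded by $C_K(\cN+1)$, and $\cN\leq2d+4j$ on $X^j\Phi_N$. Moreover $[D_\alpha,X]=N^{-1/2}\tilde X$, where $\tilde X$ has the same form as $X$, commutes with it, and satisfies (\ref{eq:Xbd}) with a constant $C_K$. Hence $D_\alpha\Psi_N=e^{-X}D_\alpha\Phi_N+o(1)$.

For $\cK$ we use $\xi_{n\sigma}e^{-X}=e^{-X}c_{n\sigma}$. For $\eps_n>K$ we have $[c_{n\sigma},G_{nm}]=N^{-1/2}c_{m\sigma}$, and $c_{m\sigma}$ commutes with $X$ and with all $G_{n'm'}$, $(m',n')\in I_>$. Therefore
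\[
\xi_{n\sigma}\Psi_N=N^{-1/2}\sum_mc_{m\sigma}\Theta_{mn},\qquad\Theta_{mn}=e^{-X}\frac{\partial\Phi_N}{\partial G_{nm}} .
\]
This vanishes for all but finitely many $n$, and
\[
\sum_\sigma\|\xi_{n\sigma}\Psi_N\|^2=\frac1N\sum_{m,m'}\la\Theta_{mn},T_{mm'}\Theta_{m'n}\ra\to\sum_m\|e^{-\bX}b_{mn}\Phi\|^2 .
\]
With (\ref{eq:inter}), we have shown that $\|\Psi_N\|\to\|e^{-\bX}\Phi\|$ and
\begin{equation}\label{eq:uplim}
\la\Psi_N,(H_P+\cK+\cW+\cC+t\cN_Q)\Psi_N\ra\to\la e^{-\bX}\Phi,(\fq_K+t\fn_>)e^{-\bX}\Phi\ra .
\end{equation}

{\it Step 4. (The term $\cV$.)} We have $\la\Psi_N,\cV\Psi_N\ra\leq N^2\|V_N^{1/2}(1-f_N\Pi)_{12}\Psi_N\|^2$, and
\begin{equation}\label{eq:Vsplit}
(1-f_N\Pi)_{12}=\frac gN(\zeta_{1/N})_{12}+(Q_1P_2+P_1Q_2)+(Q_1Q_2+\eta_{12}).
\end{equation}
Note that $V_N(x)\leq C|x|^{-2}\one(|x|\leq C/N)$. By Hardy's inequality and Lemma \ref{lm:two} i), $\|V_N^{1/2}\zeta_{1/N}\|\to0$. So the first term in (\ref{eq:Vsplit}) contributes $o(1)$.

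Since $\|V_N\|_1=C/N$ and the $\ph_a$ are bounded, the second term contributes at most $(C+C_Kd/N)\la\Psi_N,\cN_Q\Psi_N\ra$.

For the third term, let $X'=\sum_{3\leq i<j}\eta_{ij}$ and $Y_i'=\sum_{j\geq3}\eta_{ij}$ for $i=1,2$. Products of $\eta$'s with a common index vanish, so
\[
e^{-X}=e^{-X'}\big[(1-Y_1')(1-Y_2')-\eta_{12}\big].
\]
It follows that
\[
(Q_1Q_2+\eta_{12})\Psi_N=e^{-X'}(Q_1-Y_1')(Q_2-Y_2')\Phi_N .
\]
Fix $x_1$ and $x_2$. A factor $Q_i$ selects one of the finitely many orbitals $\ph_n\in\ran Q$ that occur in $\Phi_N$. As $\cN_Q\leq d$ on $\Phi_N$, it gains $N^{-1/2}$ in norm. By (\ref{eq:su2}), a factor $Y_i'$ is bounded by $C_dN^{1/2}\sum_{a,a'}\|(\eta\,\ph_a\otimes\ph_{a'})(x_i,\cdot)\|$. By (\ref{eq:Xbd}), $e^{-X'}$ is bounded on the resulting vectors.

The norm of $(Q_1Q_2+\eta_{12})\Psi_N$ in the remaining variables is therefore at most $N^{-1}v(x_1)v(x_2)$. Here $v$ is bounded in $L^4$ uniformly in $N$, by Lemma \ref{lm:two} i). So this term contributes at most $C\|V_N\|_1\|v\|_4^4=o(1)$.

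Altogether $\la\Psi_N,\cV\Psi_N\ra\leq C\la\Psi_N,\cN_Q\Psi_N\ra+o(1)$, with $C$ independent of $K$. Prop. \ref{prop:up} now follows from (\ref{eq:ren}) and (\ref{eq:uplim}).\qed

\section{Analysis of Low-Energy States}\label{sec:low}

In this section we prove Prop. \ref{prop:low}. We work along a subsequence realizing $\liminf(E_N-Ne)$, and pass to further subsequences when needed.

\medskip

{\it Step 1. (Selection of $\g$.)} Fix $\delta>0$, and let $O_1,\dots,O_r$ be a basis of the Hermitian matrices on the shell. The $\hat O_t$ are bounded and commute with $\cN$, and $[\hat O_t,\hat O_{t'}]=O(N^{-1})$. We apply Lemma \ref{lm:IMS} to a ground state of $H_N$, successively for $\cN/N,\hat O_1,\dots,\hat O_r$. Each time we use a partition of unity that cuts the spectrum into windows of length at most $\delta$.

The number of resulting pieces does not depend on $N$, and their squared norms add up to one. The expectations of $H_N-E_N\geq0$ in the pieces add up to $O(N^{-1})$. By Theorem \ref{thm:1}, the pieces whose window for $\cN/N$ does not meet $[0,\delta]$ have total weight $o(1)$. So there is a piece with $\cN\leq2\delta N$ whose norm is bounded away from zero. After normalization it is a vector $\Psi$ with energy $E_N+o(1)$. Hence $\la\cN\ra\leq C$, with $C$ independent of $\delta$.

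Let $y_t$ be the centre of the window for $\hat O_t$. Choose a smooth compactly supported $\vartheta$, with $|\vartheta|\leq\delta$, that equals $x-y_t$ on this window. Smooth functions of the $\hat O_t$ commute up to operators of norm $O(N^{-1})$, and these operators commute with $\cN\leq CN$. Therefore
\[
\|(\cN+1)^{1/2}(\hat O_t-y_t)\Psi\|\leq\|(\cN+1)^{1/2}\vartheta(\hat O_t)\Psi\|+o(1)\leq C\delta+o(1).
\]

Now let $\delta=\delta_N\to0$ slowly, and let the $y_t$ converge. Their limits define $\g$ on the shell, and we set $\g=\nu$ on $\ran P_-$ and $\g=0$ on $\ran(1-P_0)$. We choose the $\ph_n$ to diagonalize $\g$. This gives unit vectors $\Psi_N=\one(\cN\leq2\delta_NN)\Psi_N$, with energy $E_N+o(1)$ and $\la\cN\ra\leq C$, such that
\begin{equation}\label{eq:conc}
\|(\cN+1)^{1/2}(T_{mn}/N-\g_m\delta_{mn})\Psi_N\|\to0\qquad\text{for all }m,n .
\end{equation}
For indices that are not both in the shell, (\ref{eq:conc}) follows from (\ref{eq:su2}) and $\cN\leq2\delta_NN$.

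The Pauli principle gives $0\leq\g\leq\nu$. By (\ref{eq:coer}), $\|D_\alpha\Psi_N\|\leq C_K$. Dividing by $N^{1/2}$, we find $\int w_\alpha(\rho_\g-\rho)=0$ for all $\alpha$. So $\rho_\g=\rho$ and $\g\in\fM$. Moreover $\la\cC\ra\to\fc_K$.

By (\ref{eq:coer}) and (\ref{eq:tight}), used with the cutoff $K_0$, we have $\la\cN_Q\ra\leq\tau_K$. Since $\cV\geq0$, (\ref{eq:ren}) implies
\begin{equation}\label{eq:low1}
\liminf\,(E_N-Ne)\geq\liminf\,\la H_P+\cK+\cW\ra+\fc_K-\tau_K .
\end{equation}

{\it Step 2. (The limiting covariance.)} For $(m,n)\in I$ with $\eps_n>\eps_m$, let $b^N_{mn}=(\g_m-\g_n)^{-1/2}G_{mn}$. If $\g_m=\g_n$ and $m,n$ are not both in the shell, then $G_{mn}\Psi_N\to0$. This follows from (\ref{eq:conc}), with the first bound in (\ref{eq:su2}) if $\g_m=0$ and the second if $\g_m=\nu$. For $m=n$ it follows from $|T_{mm}-N\g_m|\leq\cN$.

Hence, on $\Psi_N$ and up to $o(1)$, $D_\alpha$ is the sum of a linear combination of the $b^N_s,b^{N*}_s$ and of
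\[
Z_\alpha^N=\sum_{\eps_m=\eps_n=0}\la\ph_m,w_\alpha\ph_n\ra\,G_{mn}.
\]
In particular, $\|Z_\alpha^N\Psi_N\|$ is bounded. We may assume that all inner products between the vectors $b_s^N\Psi_N$, $b_s^{N*}\Psi_N$ and $Z_\alpha^N\Psi_N$ converge. By (\ref{eq:su2}), convergence extends to linear combinations with square summable coefficients.

We denote the limits by $\Gamma(b_s^*b_{s'})$, $\Gamma(Z_\alpha b_s)$, and so on. They form a positive semidefinite covariance $\Gamma$. By (\ref{eq:conc}),
\[
\la[G_{mn},G_{n'm'}]\ra\to\delta_{mm'}\delta_{nn'}(\g_m-\g_n).
\]
So $\Gamma$ has the same commutators as the Fock space operators, if $Z_\alpha$ is identified with the zero frequency part of $F(w_\alpha)$. Every term of (\ref{eq:q}) can be evaluated in $\Gamma$, and $\la\cW\ra$ converges to the value of the two sums over $\alpha$.

\medskip

{\it Step 3. (The kinetic terms.)} Let $x_\sigma$ and $z_m$ be vectors, with $m$ running over the indices with $\g_m>0$. Expanding $\sum_\sigma\|x_\sigma-N^{-1/2}\sum_mc_{m\sigma}z_m\|^2\geq0$ gives
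\begin{equation}\label{eq:gram}
\sum_\sigma\|x_\sigma\|^2\geq2\re\sum_m\la y_m,z_m\ra-\frac1N\sum_{m,m'}\la z_m,T_{mm'}z_{m'}\ra ,
\end{equation}
where $y_m=N^{-1/2}\sum_\sigma c_{m\sigma}^*x_\sigma$. We will take $z_m=y_m/\g_m$.

For $\eps_n>0$ and $x_\sigma=c_{n\sigma}\Psi_N$, we have $y_m=G_{mn}\Psi_N$. The operator $G_{mn}$ is bounded by $C(\cN+1)^{1/2}$, and its commutator with $T_{m'm''}/N$ is $N^{-1}$ times an operator of the same kind. So (\ref{eq:conc}) allows us to replace $T_{mm'}/N$ by $\g_m\delta_{mm'}$ in (\ref{eq:gram}). We obtain
\begin{equation}\label{eq:part}
\liminf\,\la T_{nn}\ra\geq\sum_{m:\,\g_m>0}\Gamma(b_{mn}^*b_{mn}).
\end{equation}

For $\eps_n>K$ and $x_\sigma=\xi_{n\sigma}\Psi_N$, (\ref{eq:X}) gives
\[
y_m=\Big[G_{mn}+\sum_{a,a',n'}\la\ph_n\otimes\ph_{n'},N\eta\,\ph_a\otimes\ph_{a'}\ra\,\frac{T_{ma}}N\,G_{n'a'}\Big]\Psi_N .
\]
By (\ref{eq:conc}) and Lemma \ref{lm:two} i), $y_m=\g_m^{1/2}(b^N+\he^0b^{N*})_{mn}\Psi_N+o(1)$. The same argument and Fatou's lemma then give $\liminf\la\cK\ra\geq\Gamma(\bK^0)$.

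For holes, let $\eps_m<0$, and exchange creation and annihilation operators in (\ref{eq:gram}). We take $x_\sigma=c_{m\sigma}^*\Psi_N$, and let $n$ run over a finite set of indices with $\g_n<\nu$. Now $y_n=-G_{mn}\Psi_N$, and $N^{-1}\sum_\sigma c_{n\sigma}c_{n'\sigma}^*$ can be replaced by $(\nu-\g_n)\delta_{nn'}$. Choosing $z_n=y_n/(\nu-\g_n)$ and exhausting the indices, we find
\begin{equation}\label{eq:hole}
\liminf\,\la q-T_{mm}\ra\geq\sum_{n:\,\g_n<\nu}\Gamma(b_{mn}^*b_{mn}).
\end{equation}

We multiply (\ref{eq:part}) by $\eps_n$ for $\eps_n\leq K$, multiply (\ref{eq:hole}) by $|\eps_m|$, and add. This bounds $\liminf\la H_P\ra$ below by the value of the first sum in (\ref{eq:q}). The same inequalities show that $\Gamma(\fn)<\infty$. With (\ref{eq:low1}), we arrive at
\begin{equation}\label{eq:low2}
\liminf\,(E_N-Ne)\geq\Gamma(\fq_K)-\tau_K .
\end{equation}

{\it Step 4. (Classical variables.)} It remains to show that $\Gamma(\fq_K)\geq e_K^0(\g)$. Let $\cZ$ be the real span of the symbols $Z_\alpha$, and let $\cZ_0$ be the kernel of the commutator form on $\cZ$. Elements of $\cZ_0$ commute with all our variables. Choose $\Xi_1,\dots,\Xi_j\in\cZ_0$ that are orthonormal for $\Gamma$ and span $\cZ_0$ modulo null vectors. For Hermitian linear variables $L,L'$, put
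\[
\Gamma'(LL')=\Gamma(LL')-\sum_t\Gamma(L\Xi_t)\,\Gamma(\Xi_tL').
\]
The numbers $\Gamma(L\Xi_t)$ are real. So $\Gamma'$ is positive semidefinite, has the same commutators as $\Gamma$, and vanishes on $\cZ_0$.

The difference $\Gamma(\fq_K)-\Gamma'(\fq_K)$ is a sum of values of $\fq_K-\fc_K$ at the classical configurations $L\mapsto\Gamma(L\Xi_t)$, in which the $b_s$ are complex numbers and the $Z_\alpha$ are real numbers. By (\ref{eq:Bb}) and $\|\he^0\|\leq1/8$, each value is at least
\[
\Big(\frac K2-C\Big)\sum_{s\in I_>}|b_s|^2\geq0 .
\]

A symplectic complement of $\cZ_0$ in $\cZ$ consists of finitely many canonical pairs. On these pairs and on the modes of positive frequency, $\Gamma'$ is the covariance of a quasi-free density matrix with finite expected number of bosons \cite{DG}. On Fock space, $\cZ_0$ is represented by commuting field operators in the remaining tensor factor. There we choose a squeezed state in which their second moments are arbitrarily small. Thus $\Gamma'(\fq_K)$ is a limit of expectations of $\fq_K$ in density matrices, and $\Gamma'(\fq_K)\geq e^0_K(\g)$. With (\ref{eq:low2}), this proves Prop. \ref{prop:low}.\qed

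\appendix

\section{Properties of the two-body kernels}\label{app:two}

\begin{proof}[Proof of Lemma \ref{lm:two}]
By Newton's theorem, $0\leq\omega_\lambda\leq(8\pi|x|)^{-1}$ and $|\nabla\omega_\lambda|\leq(8\pi|x|^2)^{-1}$. Away from the origin, $\omega_\lambda$ and its gradient converge to $\omega_0=(8\pi|x|)^{-1}$ and its gradient. For $u\in\ran\Pi$, with $\nabla_A=\nabla+iA$,
\[
\sH(\omega_\lambda u)=J_\lambda u+r_\lambda,\qquad r_\lambda=\omega_\lambda\sH u-2\nabla\omega_\lambda\cdot(\nabla_{A,x}-\nabla_{A,y})u .
\]
By dominated convergence, $\omega_\lambda u$ and $|x-y|\,r_\lambda$ are continuous in $L^2(\bR^6)$ for $\lambda\in[0,1]$. By the Hardy and diamagnetic inequalities, $r_\lambda$ is then continuous in the dual of the form domain of $\sH$. With $\sL=1-Q\otimes Q=P_1+P_2-P_1P_2$, we have
\begin{equation}\label{eq:kz}
\kappa_\lambda u=(Q\otimes Q)\,\omega_\lambda u-Rr_\lambda,\qquad\zeta_\lambda u=\sL\,\omega_\lambda u+Rr_\lambda .
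\end{equation}
The term $Rr_\lambda$ converges in the form domain. So does $\sL\omega_\lambda u$, because
\[
P_2\big(\omega_\lambda\,\ph_a\otimes\ph_{a'}\big)=\sum_{\eps_n\leq K}\big[\ph_a\,\big(\omega_\lambda*\bar\ph_n\ph_{a'}\big)\big]\otimes\ph_n
\]
and the convolutions converge uniformly together with their gradients. The form domain embeds in $L^4_xL^2_y$ by Sobolev's inequality, and $\omega_\lambda u$ is bounded in that space. This proves i).

For fixed $u$, the vectors $\omega_\lambda u$ form a compact set in $L^2$, and $\|Rr_\lambda\|\leq CK^{-1/2}$. So ii) follows from (\ref{eq:kz}).

For iii), let $M_\lambda$ be the operator with kernel $\ph_a(x)J_\lambda(x-y)\ph_{a'}(y)$. Its norm is at most $\|\ph_a\|_\infty\|\ph_{a'}\|_\infty$, and it converges strongly to multiplication by $\ph_a\ph_{a'}$. As an integral operator,
\[
\fh_1^{1/2}\kappa_\lambda u=\int_0^\infty\fh^{1/2}e^{-t\fh}Q\;M_\lambda\;(e^{-t\fh}Q)^{T}\,dt .
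\]
The two outer factors are compact, with norms at most $t^{-1/2}$ and $e^{-tK}$. This gives the bound, and norm convergence follows by dominated convergence.

For iv), we use $J_\lambda u=\sH\omega_\lambda u-r_\lambda$ and (\ref{eq:kz}) to write
\[
\la u,S_\lambda u\ra=\la J_\lambda u,\zeta_\lambda u\ra=\la\sL\omega_\lambda u,\sH\sL\omega_\lambda u\ra-\la\sL\omega_\lambda u,r_\lambda\ra-\la r_\lambda,\zeta_\lambda u\ra+\la\omega_\lambda u,r_\lambda\ra .
\]
The first three terms converge. The left side is real, so we need only the real part of the last term. Let $m(z)=\int|u(y+z,y)|^2dy$. This is a finite sum of correlations of exponentially decaying $C^1$ functions, so it is $C^2$ with decaying derivatives. Integrating by parts,
\[
\re\la\omega_\lambda u,r_\lambda\ra=\re\la\omega_\lambda^2u,\sH u\ra+\int\omega_\lambda^2\,\Delta m ,
\]
which converges by dominated convergence. All limits are expressed through $\omega_0$, so they do not depend on $J$.
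\end{proof}

\section{Proof of Proposition \ref{prop:lead}}\label{app:lead}

The argument is a variant of the generalized Dyson lemma of \cite{LSS}: only the kinetic energy above the cutoff $K$ is spent on scattering. Since $\cN\leq CN$, it is enough to consider unit vectors $\Psi$ with $\la H_N\ra\leq CN$. For these, $\la h_1\ra\leq C$ and $\la\cN_Q\ra\leq CN/K$.

Divide $\bR^3$ into cubes $B$ of side $\ell$, and let $M=\lceil2\|\rho\|_\infty N\ell^3\rceil$. Fix the positions $y_2,\dots,y_N$ of all particles but the first, and put $\psi=\Psi(\cdot,y_2,\dots,y_N)$ and $u=P\psi$. The functions $u$, $\nabla u$, $\nabla_Au$ and $\fh u$ are bounded by $C_K\|\psi\|$. In each cube we select the $M$ points $y_j$ with the smallest labels, or all of them if there are fewer. Sums $\sum'$ run over the selected points, and a subscript $j$ denotes translation by $y_j$.

Let $\chi$ be a smooth cutoff, equal to one for $|x|\leq1$ and zero for $|x|\geq2$. Put $\tilde\omega=\chi(\cdot/\ell)(1-f_N)$ and $w=\sum'\tilde\omega_j$. For large $N$,
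\[
-2\Delta\tilde\omega=U-\tilde U,\qquad|\tilde U|\leq\frac C{N\ell^3}\one(|x|\leq2\ell).
\]
The selection ensures that $\sum'|\tilde U_j|\leq C$. Moreover $\|w\|_2+\|\nabla w\|_{6/5}\leq C\ell^{1/2}$.

We expand the non-negative quantities $\|\fh^{1/2}Q(\psi+wu)\|^2$ and $\frac12\int V_{N,j}|\psi-f_{N,j}u|^2$, the latter for selected $j$. We use
\begin{gather*}
\fh(wu)=(-\Delta w)u+w\,\fh u-2\nabla w\cdot\nabla_Au,\\
\la wu,\fh Q\,wu\ra\leq\int|\nabla w|^2|u|^2+\re\la w^2u,\fh u\ra+C\|wu\|^2 ,
\end{gather*}
and Sobolev's inequality for $Q\psi$. The result is
\begin{equation}\label{eq:dyson}
\begin{split}
\Big\la\psi,\Big(\fh Q+\frac12\sum_jV_{N,j}\Big)\psi\Big\ra\geq{}&{\sum_j}'\int\Big(U-\frac12Uf_N-|\nabla\tilde\omega|^2\Big)_j|u|^2-C\|Q\psi\|\|\psi\|\\
&-C_K\ell^{1/2}\la\psi,(h+1)\psi\ra-\frac{C_K\|\psi\|^2}{N^2}\sum_{j\neq l}\frac{\one(|y_j-y_l|\leq4\ell)}{|y_j-y_l|}.
\end{split}
\end{equation}
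The last term bounds the off-diagonal part of $\int|\nabla w|^2|u|^2$. By Hardy's inequality, its integral over the $y_j$ is at most $C_K\ell$.

The weight in the first term is supported in $|x|\leq2\ell$ and has $L^1$-norm $O(N^{-1})$. Since $\int|\nabla f_N|^2=\frac12\int U(1-f_N)$, its integral is $g/2N+O(N^{-2}\ell^{-1})$. Now $|u|^2$ is Lipschitz. So, up to an error $(C_K\ell+o(1))\|\psi\|^2$, the first term equals $\int W|u|^2$, where
\[
W=\frac g{2N\ell^3}\sum_B\#\{\text{selected points in }B\}\;\one_B\leq C .
\]
Replacing $u$ by $\psi$ costs another $C\|Q\psi\|\|\psi\|$.

We integrate over the $y_j$ and sum over the choice of the first particle. Let $n_B$ be the total number of particles in $B$. Then
\[
\Big\la\dG(\fh Q)+\sum_{i<j}V_N(x_i-x_j)\Big\ra\geq\frac g{2N\ell^3}\sum_B\big\la n_B\min(n_B-1,M)\big\ra-N\big(CK^{-1/2}+C_K\ell^{1/2}+o(1)\big).
\]
Put $m_B=N\int_B\rho\leq M/2$. Then $n_B\min(n_B-1,M)\geq2m_Bn_B-m_B^2-n_B$. Let $\rho_\ell$ be the average of $\rho$ over the cubes, so that $\|\rho_\ell-\rho\|_\infty\leq C\ell$ and $\int\rho_\ell^2\leq\int\rho^2$. The first term on the right is therefore at least
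\[
g\la\dG(\rho)\ra-\frac g2N\int\rho^2-C\ell N-\frac g{2\ell^3}.
\]
Inserting this in (\ref{eq:dec}), and using $H_P\geq c(\cN-\cN_Q)$, we obtain
\[
\la H_N-Ne\ra\geq c\la\cN\ra-N\big(CK^{-1/2}+C_K\ell^{1/2}+o(1)\big).
\]
We choose first $K$ large, then $\ell$ small, and finally $N$ large.\qed

\end{document}
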